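# A finite distance formula for hierarchically hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hierarchically hyperbolic space of bounded geometry is quasi-isometric, by a map that coarsely preserves medians, to a CAT(0) cube complex of bounded degree that embeds isometrically in a finite product of trees. The Behrstock–Hagen–Sisto distance formula can therefore be replaced by a finite sum of tree metrics with no threshold. This applies to every hierarchically hyperbolic group, with no colourability hypothesis. The degree bound is new even for mapping class groups and answers a question of Petyt.

## 1. Introduction

The distance formula of Behrstock, Hagen and Sisto [BHS19, Theorem 4.5] generalises that of Masur and Minsky [MM00]. It says that in a hierarchically hyperbolic space (HHS) $(X,\mathfrak S)$, for every large $s$,
$$d(x,y)\ \asymp \sum_{U\in\mathfrak S:\ d_U(x,y)\ge s} d_U(x,y).$$
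The right side involves infinitely many spaces, and because of the threshold it is not a metric.

A map is *quasimedian* if it preserves (coarse) medians up to bounded error. A space has *bounded geometry* if it is quasi-isometric to a connected graph of bounded degree. Every finitely generated group has bounded geometry.

### Previous results

For mapping class groups, Bestvina, Bromberg and Fujiwara [BBF15] turned the distance formula into a quasi-isometric embedding in a finite product of hyperbolic spaces. Hume [Hum17] replaced those spaces by trees.

The extensions to hierarchically hyperbolic groups (HHGs) assume *colourability*: $\mathfrak S$ splits into finitely many families of pairwise transverse elements, permuted by the group. Hagen [Hag23] showed that this can fail. Assuming it, Hagen and Petyt [HP22] obtained a quasimedian quasi-isometric embedding in a finite product of hyperbolic spaces. The strongest previous result I know is the following.

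> **Petyt [Pet21, Theorem B and its proof].** A colourable HHG has a quasimedian quasi-isometric embedding in a finite product of trees, and a quasimedian quasi-isometry to a finite-dimensional CAT(0) cube complex.

That construction does not give local finiteness. Petyt asks in [Pet21, §1] whether mapping class groups, or colourable HHGs, are quasimedian quasi-isometric to cube complexes of bounded degree, as hyperbolic groups are [HW12].

Without colourability, it was known that hulls of finite sets have cubical models, with constants depending on the number of points [BHS21], and that uniformly proper HHSs have finite asymptotic dimension [BHS17b]. Durham, Minsky and Sisto ask whether colourability is needed for finite Assouad–Nagata dimension [DMS25, Question 6.3].

### New results

**Theorem A.** *Let $X$ be an HHS of bounded geometry. There are a CAT(0) cube complex $Q$ and a quasimedian quasi-isometry $X\to Q$ such that*

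1. *the vertices of $Q$ have bounded degree, and*
2. *the 1-skeleton of $Q$ embeds isometrically in a finite $\ell^1$-product of simplicial trees.*

*In particular, there are trees $T_1,\dots,T_N$, quasimedian maps $f_i\colon X\to T_i$, and $\lambda\geq 1$ such that for all $x,y\in X$,*
$$\lambda^{-1}d(x,y)-\lambda\ \le\ \sum_{i=1}^N d_{T_i}(f_i(x),f_i(y))\ \le\ \lambda\, d(x,y)+\lambda .$$

The hypothesis is necessary, since conclusion (1) implies it. Theorem A removes colourability and the group action from Petyt's theorem, and answers both parts of his question positively.

Trees have Assouad–Nagata dimension at most one, and this dimension is subadditive under products [LS05]. We therefore get the following.

**Corollary.** *Every HHS of bounded geometry, in particular every HHG, has finite asymptotic Assouad–Nagata dimension and embeds quasi-isometrically in $\ell^1$.*

This answers the question of Durham, Minsky and Sisto for uniformly proper spaces. Some uniformity is needed: attaching a net of $\mathbb H^n$ at the $n$th vertex of a ray, for every $n$, gives a locally finite hyperbolic graph of infinite asymptotic dimension.

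The first step of the proof shows that a colouring always exists once invariance is not required.

**Theorem B.** *If $(X,\mathfrak S)$ is an HHS of bounded geometry, there is $s_0$ such that $\{U\in\mathfrak S:\operatorname{diam}\pi_U(X)>s_0\}$ is a finite union of families of pairwise transverse elements.*

For cube complexes, the same method gives an exact formula. A *ladder of length $n$* consists of hyperplanes $W_1,\dots,W_n,V_1,\dots,V_n$ such that $V_j$ crosses $W_i$ if and only if $i\ge j$.

**Theorem C.** *A CAT(0) cube complex of bounded degree whose ladders have bounded length embeds isometrically in a finite product of trees. This applies to every bounded-degree CAT(0) cube complex with a factor system in the sense of [BHS17a].*

The hyperbolic case is due to Haglund [Hgl08, Proposition 10.18]. Bounded degree alone does not suffice [CH13], even in dimension two [DP26].

The constructions are not equivariant. For mapping class groups of large genus, $Q$ cannot be made equivariant [KL96]. The trees may have infinite valence, and I do not optimise their number.

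### Method

For Theorem B, we show that the chromatic number $\chi$ of suitable finite orthogonality graphs satisfies $\chi=O(\log\chi)$. This uses separating families [KS73], in the spirit of Linial's colour reduction [Lin92]. Lemma 3.2 is a relative of Durham's strong passing-up property [Dur23].

For Theorem A, we cut each hyperbolic space only where no subdomain has a large projection, an idea related to the thick distance of [BBF21]. We make the cuts nested by a saturation argument of the kind used in [LS05], and apply Sageev's construction.

## 2. Background

We use [BHS19, Definition 1.1]. Elements of $\mathfrak S$ are called *domains*. Each domain $U$ has a geodesic hyperbolic space $\mathcal CU$ and a projection $\pi_U\colon X\to\mathcal CU$.

Two domains are nested ($\sqsubseteq$, written $\sqsubset$ when proper), orthogonal ($\perp$), or transverse ($\pitchfork$), and these cases are exclusive. If $W\sqsubseteq U$ and $U\perp V$, then $W\perp V$. We may assume $\mathfrak S\neq\emptyset$, so there is a unique maximal domain. The *level* of $U$ is the greatest length of a chain with top $U$; levels are bounded. A bounded set $\rho^U_T\subset\mathcal CT$ is defined whenever $U\sqsubset T$ or $U\pitchfork T$.

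Until Section 6, $X$ has bounded geometry. Pulling the structure back along a quasi-isometry, we assume that $X$ is the vertex set of a connected graph of bounded degree. "Bounded" means bounded in terms of this degree and the HHS structure. We replace each set $\pi_U(x)$ and $\rho^U_T$ by one of its points.

Fix a base point $o\in X$. We suppress $\pi_U$ from the notation and write
$$|x|_U=d_U(o,x),\qquad (x|y)_U=\tfrac12\big(|x|_U+|y|_U-d_U(x,y)\big).$$
We write $[x,y]_U$ for a geodesic from $\pi_U(x)$ to $\pi_U(y)$. A point $w\in X$ is *between* $x$ and $y$ if, for every $U$, the point $\pi_U(w)$ is within $1$ of every geodesic $[x,y]_U$. For $Z\subset X$, the hull $H_\kappa(Z)$ is the set of $w\in X$ such that each $\pi_U(w)$ is within $\kappa$ of some geodesic joining two points of $\pi_U(Z)$.

We multiply the metrics of all the spaces $\mathcal CU$ by one small constant. Then the following hold, for some constant $\Lambda$ and some non-decreasing function $\theta$.

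**(H1)** Each $\pi_U$ is $1$-Lipschitz, and $(x|z)_U\ge\min\{(x|y)_U,(y|z)_U\}-1$ for all points $x,y,z$ of $\mathcal CU$.

**(H2)** If $U\pitchfork V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le1$ for all $x\in X$.

**(H3)** If $W\sqsubset T$ and $d_W(x,y)>1$, then every $[x,y]_T$ passes within $1$ of $\rho^W_T$.

**(H4)** Given $T,x,y$, there are at most $\Lambda(d_T(x,y)+1)$ domains $T_i\sqsubset T$ such that every $W\sqsubset T$ with $d_W(x,y)>1$ is nested in some $T_i$.

**(H5)** If $d_U(x,y)\le\kappa$ for all $U$, then $d(x,y)\le\theta(\kappa)$.

**(H6)** At most $\Lambda\, d(x,y)$ domains $U$ have $d_U(x,y)>1$.

**(H7)** Suppose that $U\sqsubseteq V\sqsubset T$, or that $U\perp V$ and $T$ is orthogonal to neither. Then $\rho^U_T$ and $\rho^V_T$ are both defined and are within $1$ of each other.

**(H8)** Given $U,x,y$, there is a point $p_U(x,y)\in X$ whose projection to $\mathcal CT$ is within $1$ of $\pi_T(x)$ if $T\sqsubseteq U$, of $\pi_T(y)$ if $T\perp U$, and of $\rho^U_T$ otherwise.

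**(H9)** Any two points are joined by an edge path $x_0,\dots,x_n$ in which $x_j$ is between $x_i$ and $x_k$ whenever $i\le j\le k$. We call it a *hierarchy path*. The coarse median $\mu(x,y,z)$ is between any two of $x,y,z$.

**(H10)** For each $\kappa$ there is $\kappa'$ such that, for all $Z\subset X$, the set $H_\kappa(Z)$ lies in the $\kappa'$-neighbourhood of $H_1(Z)$.

All of these come from [BHS19]. Facts (H1), (H2), (H4), (H5) and the first case of (H7) are axioms. The second case of (H7) follows from the partial realization axiom applied to $\{U,V\}$. Fact (H3) is Proposition 1.13, (H6) follows from Theorem 4.5, and (H8) is Construction 5.10. Fact (H9) follows from Theorem 4.4, the Morse lemma, and the definition of $\mu$ in Theorem 7.3. Fact (H10) is Proposition 6.4(4).

## 3. Colouring the domains

**Lemma 3.1.** *Let $G$ be a finite graph. Suppose each vertex $u$ is given sets $A(u),B(u),C(u)$, each of at most $k$ vertices, such that:*

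1. *$A(u)\cap B(u)=\emptyset$;*
2. *if $u$ and $v$ are adjacent, then $A(u)\cap B(v)\ne\emptyset$;*
3. *if $a\in A(u)$ and $b\in B(u)$ are not adjacent, then $a\in C(b)$.*

*Then the chromatic number $\chi$ of $G$ is bounded in terms of $k$.*

*Proof.* Form a second graph by joining each $b$ to the elements of $C(b)\setminus\{b\}$. Each of its subgraphs has average degree at most $2k$, so it is $(2k+1)$-colourable. Hence there is a colouring $c$ with $n=(2k+1)\chi$ colours that is proper for both graphs. By (1) and (3), the sets $c(A(u))$ and $c(B(u))$ are disjoint for every $u$.

There are at most $(n+1)^{2k}$ ordered pairs $(P,P')$ of disjoint sets of at most $k$ colours each. A uniformly random set of colours contains $P$ and misses $P'$ with probability at least $4^{-k}$. Let $m=\lfloor 2k4^k\ln(n+1)\rfloor+1$, so that $(n+1)^{2k}(1-4^{-k})^m<1$. By the union bound, there is a list of $m$ sets of colours such that, for every pair $(P,P')$, some listed set contains $P$ and misses $P'$.

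Assign to $u$ a listed set $F(u)$ that contains $c(A(u))$ and misses $c(B(u))$. If $u,v$ are adjacent and $w\in A(u)\cap B(v)$, then $c(w)\in F(u)\setminus F(v)$. So $F$ is a proper colouring of $G$, and
$$\chi\le 2k4^k\ln\big((2k+1)\chi+1\big)+1 .$$
This bounds $\chi$. ∎

For $y\in X$, let $E_\kappa(y)$ be the set of domains $W$ such that $|y|_W>2$ and, for every $T\sqsupset W$, the point $\rho^W_T$ is within $\kappa$ of $\pi_T(o)$ or of $\pi_T(y)$.

**Lemma 3.2.** *For each $\kappa$, the cardinality of $E_\kappa(y)$ is bounded independently of $y$.*

*Proof.* Fix a domain $T$. Let $z$ be the first vertex of a hierarchy path from $o$ to $y$ with $|z|_T\ge\kappa+4$, or let $z=y$ if there is none. Then $|z|_T\le\kappa+5$.

Let $W\in E_\kappa(y)$ satisfy $W\sqsubset T$ and $d_T(o,\rho^W_T)\le\kappa$. If $z\ne y$, every point of $[z,y]_T$ has distance from $\pi_T(o)$ at least
$$|y|_T-d_T(z,y)\ge |z|_T-2\ge\kappa+2 .$$
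So $d_W(z,y)\le1$ by (H3). This also holds if $z=y$, so $|z|_W>1$ in both cases. By (H4), all such $W$ are nested in members of a list of at most $\Lambda(\kappa+6)$ proper subdomains of $T$.

The same argument applies with $o$ and $y$ exchanged. Let $n_\ell$ be the supremum, over domains $T$ of level at most $\ell$, of the number of elements of $E_\kappa(y)$ nested in $T$. Then $n_1\le1$ and $n_\ell\le1+2\Lambda(\kappa+6)n_{\ell-1}$. Since levels are bounded, the lemma follows. ∎

*Proof of Theorem B.* Call $U$ *large* if $|y|_U\ge10$ for some $y\in X$. This holds whenever $\operatorname{diam}\pi_U(X)>20$. We colour all large domains.

It suffices to give orthogonal large domains different colours, since adding the level to the colour then separates nested ones. For finite $Y\subset X$, let
$$D=\{U: |y|_U\ge10\text{ for some }y\in Y\}.$$
This set is finite by (H6), and every finite set of large domains lies in such a $D$. By the de Bruijn–Erdős compactness theorem, it suffices to bound the chromatic number of the graph $(D,\perp)$ independently of $Y$.

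For $U\in D$, choose $y_U\in Y$ with $|y_U|_U\ge10$, and put
$$e_U=p_U(y_U,o),\qquad g_U=p_U(o,o).$$
By (H7) and (H8), if $U,V\in D$ are orthogonal and $T$ is orthogonal to neither, then
$$d_T(e_U,e_V)\le3\quad\text{and}\quad d_T(e_U,g_V)\le3. \tag{3.1}$$
Let $R=\theta(21)$ and define
$$\begin{aligned}
A(U)&=\{U\}\cup\{W\in D\cap E_{25}(e_U): |e_U|_W>5\},\\
B(U)&=\{W\in D: W\perp U,\text{ and } d_W(g_U,z)>1\text{ for some }z\text{ with }d(g_U,z)\le R\},\\
C(U)&=D\cap E_{28}(e_U).
\end{aligned}$$
The sets $A(U)$ and $C(U)$ have bounded size by Lemma 3.2. So does $B(U)$, by (H6) and the degree bound. We check the three conditions of Lemma 3.1.

*Condition (1).* If $W\perp U$, then $|e_U|_W\le1$. So no element of $A(U)$ is orthogonal to $U$.

*Condition (3).* Suppose $W\in A(U)$ and $V\in B(U)$ are not orthogonal. Then $W\ne U$, and every $T\sqsupseteq W$ is orthogonal to neither $U$ nor $V$. By (3.1), $d_T(e_U,e_V)\le3$ for all such $T$. Hence $W\in E_{28}(e_V)$, and so $W\in C(V)$.

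*Condition (2).* Let $U,V\in D$ be orthogonal. Put $g=g_V$ and $q=p_V(o,e_U)$. By (H8),
$$d_T(g,q)\le2\ \text{ if }T\not\perp V,\qquad \big|\,d_T(g,q)-|e_U|_T\,\big|\le2\ \text{ if }T\perp V. \tag{3.2}$$
In particular $d_U(g,q)\ge7$. If $d_T(g,q)\le20$ for all $T$, then $d(g,q)\le R$, and $U\in A(U)\cap B(V)$.

Otherwise, let $z$ be the first vertex of a hierarchy path from $g$ to $q$ for which some domain $W$ has $d_W(g,z)>20$. Then $d_T(g,z)\le21$ for all $T$, so $d(g,z)\le R$. Since $z$ is between $g$ and $q$, we have $d_W(g,q)>19$. By (3.2), $W\perp V$ and $|e_U|_W>17$. In particular $W\not\perp U$.

We claim that $|y_U|_W>15$. This is clear if $W\sqsubseteq U$. In the remaining cases $d_W(o,\rho^U_W)>16$.

- If $U\sqsubset W$, then $[o,y_U]_W$ passes within $1$ of $\rho^U_W$, by (H3).
- If $U\pitchfork W$, then (H2) gives $d_U(o,\rho^W_U)\le1$. Hence $d_U(y_U,\rho^W_U)>1$, and (H2) gives $d_W(y_U,\rho^U_W)\le1$.

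This proves the claim. So $W\in D$, and therefore $W\in B(V)$.

Finally, let $T\sqsupset W$. Then $T\not\perp U$. By (H3) applied to $g$ and $z$, we have $d_T(g,\rho^W_T)\le22$. If $T\perp V$, then $d_T(g,o)\le1$. If not, then $d_T(g,e_U)\le3$ by (3.1). Thus $W\in E_{25}(e_U)$, and so $W\in A(U)\cap B(V)$. ∎

## 4. Walls

### Markers and shadows

Set $r=1000$, $s=10r$ and $K=s+10$. A *marker* is a pair $(U,p)$ such that

- $p=p_U(z,o)$ for some $z\in X$, and $|p|_U\ge r$;
- every $W\sqsubset U$ with $|p|_W>K$ satisfies $d_U(p,\rho^W_U)>r+1$.

**Lemma 4.1.** *The markers can be coloured with finitely many colours so that distinct markers $(U,p)$ and $(V,q)$ of the same colour satisfy either $U\pitchfork V$, or $U=V$ and $d_U(p,q)>r$.*

*Proof.* Suppose $(U,p)$ and $(U,q)$ are markers with $d_U(p,q)\le r$. If $W\not\sqsubseteq U$, then $d_W(p,q)\le2$ by (H8). If $W\sqsubset U$ and $d_W(p,q)>1$, then (H3) puts $\rho^W_U$ within $r+1$ of both $\pi_U(p)$ and $\pi_U(q)$. The definition of a marker then gives $|p|_W,|q|_W\le K$. Hence $d(p,q)\le\theta(2K)$.

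By the degree bound, $X$ has a finite colouring in which distinct points at distance at most $\theta(2K)$ get different colours. Colour a marker $(U,p)$ by the colour of $p$ together with the colour of the large domain $U$ from Section 3. ∎

Fix such a colouring, with $N\geq 1$ colours. For any pair $a=(U,p)$ with $p\in X$, define
$$\delta_a(x)=|p|_U-(p|x)_U=\tfrac12\big(|p|_U+d_U(p,x)-|x|_U\big).$$
This function is $1$-Lipschitz with respect to $d_U$. It is at most the distance from $\pi_U(p)$ to any geodesic $[o,x]_U$. Define the *shadows*
$$S_a(t)=\{x\in X:\delta_a(x)\le t\},\qquad \widehat S_a=S_a(100).$$
If $a$ is a marker, then $\delta_a(p)=0$ and $\delta_a(o)\ge r$. Following an edge path from $p$ to $o$ shows that
$$\emptyset\ne S_a(t)\subsetneq S_a(t+1)\qquad(0\le t<r). \tag{4.1}$$

**Lemma 4.2.** *If $a=(U,p)$ and $\pi_U(w)$ is within $1$ of a geodesic $[x,y]_U$, then*
$$\min\{\delta_a(x),\delta_a(y)\}-3\le\delta_a(w)\le\max\{\delta_a(x),\delta_a(y)\}+3 .$$

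*Proof.* We omit the subscript $U$. Let $v\in[x,y]$ be within $1$ of $\pi_U(w)$. Then
$$(x|v)+(y|v)=|v|+(x|y).$$
Both terms on the left are at most $|v|$, so both are at least $(x|y)$. Two applications of (H1) give $(p|v)\ge\min\{(p|x),(p|y)\}-2$. This proves the upper bound.

By (H1), the smaller term on the left is at most $(x|y)+1$. So the larger, say $(x|v)$, is at least $|v|-1\ge(p|v)-1$. Then $(p|x)\ge(p|v)-2$, which proves the lower bound. ∎

For markers $a,b$ of the same colour, write $a<b$ if $S_b(110)\subsetneq S_a(110)$. This is a strict partial order.

**Lemma 4.3.** *Let $a,b$ be distinct markers of the same colour with $S_a(102)\cap S_b(102)\neq\emptyset$. Then they are comparable. If $a<b$, then $\delta_a$ varies by at most $2$ on $S_b(110)$.*

*Proof.* Write $a=(U,p)$ and $b=(V,q)$. It suffices to show that, after possibly exchanging $a$ and $b$, the function $\delta_a$ varies by at most $2$ on $S_b(110)$. Indeed, this gives $S_b(110)\subset S_a(104)$, and hence $a<b$ by (4.1).

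Suppose $U\pitchfork V$. By (H2) we may assume $d_V(o,\rho^U_V)\le1$. Every $y\in S_b(110)$ has $|y|_V\ge(q|y)_V\ge r-110$. So $d_U(y,\rho^V_U)\le1$ by (H2). Thus $\pi_U(S_b(110))$ has diameter at most $2$.

Suppose $U=V$, and assume $|p|_U\le|q|_U$. A common point of the two shadows gives $(p|q)_U\ge|p|_U-103$. Hence
$$r<d_U(p,q)\le|q|_U-|p|_U+206 .$$
For $y,z\in S_b(110)$ we obtain $(y|z)_U\ge|q|_U-111>|p|_U\ge(p|y)_U$. By (H1), $(p|z)_U\ge(p|y)_U-1$. The same holds with $y$ and $z$ exchanged. ∎

**Lemma 4.4.** *Let $\mathcal F$ be a finite nonempty set of markers of one colour. If the sets $\widehat S_b$, $b\in\mathcal F$, have connected intersection graph, then their union lies in $S_b(102)$ for some $b\in\mathcal F$.*

*Proof.* Induct on $|\mathcal F|$. Let $b$ be minimal in $\mathcal F$, and let $\mathcal F'$ be a component of the intersection graph on $\mathcal F\setminus\{b\}$. By induction, the union over $\mathcal F'$ lies in $S_{b'}(102)$ for some $b'\in\mathcal F'$. This union meets $\widehat S_b$. By Lemma 4.3 and minimality, $b<b'$ and $\delta_b\le102$ on $S_{b'}(102)$. This holds for every component. ∎

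### Definition of the walls

For a marker $a$, let $h_a$ be the union of $S_a(5)$ and all sets $\widehat S_{b_n}$ that end a finite sequence
$$S_a(5),\ \widehat S_{b_1},\ \dots,\ \widehat S_{b_n}\qquad(\text{all } b_i>a)$$
in which consecutive sets meet. By Lemma 4.4, the sets $\widehat S_{b_i}$ in such a sequence lie in one $S_b(102)$ with $b>a$. Lemma 4.3 then gives
$$S_a(5)\subset h_a\subset S_a(7). \tag{4.2}$$

Say that $h_a$ *cuts* a set $Z$ if $Z$ meets both $h_a$ and $X\setminus h_a$. By construction, $h_a$ does not cut $\widehat S_b$ when $a<b$. If $a\neq b$ have the same colour and $h_a$ meets $\widehat S_b$, then $a$ and $b$ are comparable by Lemma 4.3. This proves the key property:

> **(∗)** For distinct markers $a,b$ of the same colour, it cannot happen that $h_a$ cuts $\widehat S_b$ and $h_b$ cuts $\widehat S_a$.

**Proposition 4.5.** *The sets $h_a$ coming from markers of one colour have the following properties.*

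1. *Distinct markers give distinct sets, and any two of the sets are nested or disjoint.*
2. *At most one of them separates a given pair of adjacent vertices.*
3. *If $w$ is between $x$ and $y$, at most two of them separate $w$ from both $x$ and $y$.*
4. *If $h_a\cap h_b=\emptyset$, then $H_1(h_a)\cap H_1(h_b)=\emptyset$.*

*Proof.* (1) Suppose $a\ne b$ and $h_a$ meets $h_b$. By (∗) we may assume that $h_a$ does not cut $\widehat S_b$. Then $h_b\subsetneq\widehat S_b\subset h_a$, by (4.1) and (4.2).

For (2) and (3), say that $a$ *owns* a pair of points if the pair lies in $\widehat S_a$ and is cut by $h_a$. By (∗), a pair has at most one owner of the given colour.

(2) If $h_a$ separates adjacent vertices, both lie in $S_a(8)$. So $a$ owns the pair.

(3) Suppose $h_a$ separates $w$ from both $x$ and $y$. If $w\in h_a$, Lemma 4.2 puts $x$ or $y$ in $S_a(10)$. If $x,y\in h_a$, it puts $w$ in $S_a(10)$. So $a$ owns $\{w,x\}$ or $\{w,y\}$.

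(4) Suppose $z$ lies in both hulls. Since $z\in H_1(h_b)$, Lemma 4.2 gives $\delta_b(z)\le10$. Since $z\in H_1(h_a)$, it then gives a point $x\in h_a$ with $\delta_b(x)\le13$. Thus $h_a$ meets $\widehat S_b$. It misses the nonempty subset $h_b$, so it cuts $\widehat S_b$. By symmetry $h_b$ cuts $\widehat S_a$, contradicting (∗). ∎

### The walls measure distance

**Lemma 4.6.** *If exactly $n$ markers $a$ are such that $h_a$ separates $x$ from $y$, then $d_U(x,y)\le\max\{s,12rn\}$ for every $U$.*

*Proof.* Call these markers *separating*. Call a domain $U$ *relevant* if $d_U(x,y)\ge s$.

Let $U$ be relevant, and assume by symmetry that $|x|_U\ge|y|_U$. The interval
$$I=\big[(x|y)_U+2r,\ |x|_U\big]$$
has length at least $\frac12d_U(x,y)-2r\ge\frac14d_U(x,y)$.

Given $t\in I$, let $z$ be the first vertex of a hierarchy path from $o$ to $x$ with $|z|_U\ge t$. Put $p=p_U(z,o)$ and $a=(U,p)$. Then $|p|_U$ is within $2$ of $t$, so $|p|_U\geq r$. Also $\delta_a(x)\le2$. Hence $(p|x)_U\ge t-4>(x|y)_U+1$, and (H1) forces $(p|y)_U\le(x|y)_U+1$. Therefore
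$$\delta_a(y)\ge2r-3 .$$
If $a$ is a marker, it is separating by (4.2).

If $a$ is not a marker, there is $W\sqsubset U$ with $|p|_W>K$ and $d_U(p,\rho^W_U)\le r+1$. Since $z$ is between $o$ and $x$, we have $|x|_W>K-2$. The distance from $\rho^W_U$ to $[o,y]_U$ is at least $\delta_a(y)-r-1>1$, so $|y|_W\le1$ by (H3). Thus $W$ is relevant.

In particular, the second case cannot occur when $U$ is $\sqsubseteq$-minimal among relevant domains. So every minimal relevant domain carries a separating marker.

Now return to a general relevant $U$ and a value $t$ for which the second case occurs. Choose a minimal relevant $V\sqsubseteq W$ and a separating marker $(V,q)$. By (H7) and (H8), $d_U(q,\rho^W_U)\le2$.

In both cases we have found a separating marker whose point $q$ satisfies $\big||q|_U-t\big|\le r+5$. Values of $t$ spaced $3r$ apart therefore give distinct markers. Hence $n\ge d_U(x,y)/(12r)$. ∎

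Let $\mathcal H$ be the set of all subsets $h_a\subset X$, without repetitions. Each member comes from at most $N$ markers, by Proposition 4.5(1). Give it the colour of one of them. Let $d_{\mathcal H}(x,y)$ be the number of members of $\mathcal H$ that separate $x$ from $y$.

**Proposition 4.7.** *There is $L$ such that, for all $x,y\in X$,*
$$L^{-1}d(x,y)-4N-1\le d_{\mathcal H}(x,y)\le N\,d(x,y).$$

*Proof.* The upper bound follows from Proposition 4.5(2).

By Lemma 4.6 and (H5), there is a positive integer $L$ such that $d(x,y)\ge L$ implies $d_{\mathcal H}(x,y)\ge4N+1$. By Proposition 4.5(3), if $w$ is between $x$ and $y$, then
$$d_{\mathcal H}(x,y)\ge d_{\mathcal H}(x,w)+d_{\mathcal H}(w,y)-4N. \tag{4.3}$$

For $0\le j\le J=\lfloor d(x,y)/L\rfloor$, let $y_j$ be the first vertex at distance $jL$ from $x$ on a hierarchy path from $x$ to $y$. Then $d(y_j,y_{j+1})\ge L$, so (4.3) gives $d_{\mathcal H}(x,y_{j+1})\ge d_{\mathcal H}(x,y_j)+1$. One more application of (4.3) gives $d_{\mathcal H}(x,y)\ge J-4N$. ∎

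## 5. Proof of Theorem A

Each $h\in\mathcal H$ is nonempty and omits $o$. So the partitions $\{h,X\setminus h\}$ are distinct walls. We call $h$ and $X\setminus h$ their *sides*.

Let $Q$ be the dual CAT(0) cube complex [Sag95, Nic04]. A vertex of $Q$ chooses one side of each wall, so that any two chosen sides meet and all but finitely many contain $o$. The graph distance $d_Q$ between two vertices counts the walls on which they differ. The median $m$ is given by majority vote, and it is $1$-Lipschitz in each variable. For a side $k$, let $\hat k$ be the set of vertices that choose $k$.

Let $f(x)$ be the vertex that chooses the sides containing $x$. Then $d_Q(f(x),f(y))=d_{\mathcal H}(x,y)$, so $f$ is a quasi-isometric embedding by Proposition 4.7. It is quasimedian, because (H9) and Proposition 4.5(3), applied to the three pairs, give
$$d_Q\big(f(\mu(x,y,z)),\,m(f(x),f(y),f(z))\big)\le6N. \tag{5.1}$$

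Walls of colour $i$ do not cross, so their dual complex is a tree $T_i$. Restricting choices to each colour embeds $Q^{(1)}$ isometrically in $T_1\times\dots\times T_N$ and preserves medians. It remains to prove that $f$ is coarsely onto and that $Q$ has bounded degree.

For vertices $u,v$, let $M(u,v)$ be the set of inclusion-minimal elements among the finitely many sides chosen by $v$ but not by $u$. Any two of the latter sides meet, and so do their complements. If they have the same colour, they are therefore nested. Hence $|M(u,v)|\le N$.

### The map is coarsely onto

We first prove a coarse Helly property: *there are constants $c_n$ such that, for pairwise intersecting sides $k_1,\dots,k_n$, some $y\in X$ has $f(y)$ within $c_n$ of every $\hat k_i$.*

For $n\le2$ take $c_n=0$. For $n\ge3$ and $j=1,2,3$, choose $y_j$ for the family with $k_j$ omitted. Each $\hat k_i$ is within $c_{n-1}$ of at least two of the vertices $f(y_j)$, hence within $2c_{n-1}$ of their median. By (5.1), the point $y=\mu(y_1,y_2,y_3)$ works with $c_n=2c_{n-1}+6N$.

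Now let $v$ be a vertex of $Q$, and put $c=c_{2N}$. Choose $y$ with $f(y)$ within $c$ of $\hat k$ for all $k\in M(f(o),v)$. Then choose $y'$ with $f(y')$ within $c$ of $\hat k$ for all $k\in M(f(o),v)\cup M(f(y),v)$. Let $w=m(f(o),f(y),f(y'))$.

A side chosen by $v$ but not by $w$ omits two of $o,y,y'$. If it omits $o$ and $y$, it contains some $k\in M(f(o),v)$, and its wall separates $f(y)$ from $\hat k$. There are at most $Nc$ such sides. The same count applies to the pair $o,y'$, using $M(f(o),v)$ and $f(y')$. It also applies to the pair $y,y'$, using $M(f(y),v)$ and $f(y')$.

Thus $d_Q(v,w)\le3Nc$. By (5.1), $v$ is within $c'=3Nc+6N$ of $f(\mu(o,y,y'))$.

### The degree is bounded

Fix a vertex $v$, and choose $x\in X$ with $d_Q(f(x),v)\le c'$. A neighbour of $v$ is obtained by reversing a side that is inclusion-minimal among those chosen by $v$. We bound the number of such sides of each colour.

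Members of $\mathcal H$ of one colour that are chosen by $v$ are nested, so at most one of them is minimal. The other minimal sides of that colour have the form $X\setminus h$ with $h\in\mathcal H$. By minimality, no two of these sets $h$ are nested, so they are pairwise disjoint. By Proposition 4.5(4), their hulls $H_1(h)$ are pairwise disjoint. Balls of a given radius in $X$ have bounded cardinality, so it suffices to show that each of these hulls comes within bounded distance of $x$.

Fix such an $h$, and let $u$ be the neighbour of $v$ that chooses $h$. Pick $z_0\in h$ and write $M(f(z_0),u)=\{k_1,\dots,k_n\}$, where $n\le N$. Since $u$ chooses both $h$ and $k_j$, we can pick $z_j\in h\cap k_j$. Define
$$w_0=z_0,\quad w_j=\mu(w_{j-1},z_j,x),\qquad u_0=f(z_0),\quad u_j=m(u_{j-1},f(z_j),u).$$

Every side chosen by $u$ contains some $z_j$ with $0\le j\le n$, and is then chosen by $u_j,\dots,u_n$. Hence $u_n=u$. By (5.1) and induction,
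$$d_Q(f(w_j),u_j)\le j\,(c'+1+6N).$$
So $d_Q(f(w_n),f(x))$ is bounded, and Proposition 4.7 bounds $d(w_n,x)$.

In each $\mathcal CU$, the union of the geodesics joining points of $\pi_U(h)$ is uniformly quasiconvex. The point $w_j$ is between $w_{j-1}$ and $z_j\in h$. So the distance from $\pi_U(w_j)$ to this union grows by a bounded amount at each step. Since $n\le N$ and $d(w_n,x)$ is bounded, we get $x\in H_\kappa(h)$ with $\kappa$ bounded. By (H10), $x$ is within bounded distance of $H_1(h)$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

In this section, $Q$ is any CAT(0) cube complex of degree at most $\Delta$ whose ladders have length at most $\ell$. A colouring of the crossing graph with $n$ colours gives an isometric embedding in a product of $n$ trees, as in Section 5. So we bound the chromatic number of the crossing graph.

Fix a vertex $o$. For a hyperplane $U$, let $U^+$ be its halfspace that omits $o$. Write $W<U$ if $U^+\subsetneq W^+$, and let $P(U)$ be the finite set $\{W:W<U\}$.

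We use the standard description of vertices. A finite set of hyperplanes is exactly the set separating $o$ from some vertex if and only if it is downward closed and its halfspaces $W^+$ pairwise meet. Let $g_U$ be the vertex corresponding to $P(U)$.

If $U$ crosses $V$ and $W<U$, then $W^+$ meets both sides of $V$. Hence
$$P(U)\setminus P(V)=\{W\in P(U): W\text{ crosses }V\}. \tag{6.1}$$
This set is upward closed in $P(U)$.

By compactness, it suffices to colour each finite downward closed set $D$ of hyperplanes with a number of colours depending only on $\Delta$ and $\ell$. For $U\in D$, define three subsets of $D$.

- $C(U)$ consists of all $W$ for which there is a hyperplane $Z$, called a *witness*, such that $\{W'\in P(U):W'\text{ crosses }Z\}$ is upward closed in $P(U)$ and has $W$ as a minimal element.
- $A(U)=C(U)\cup\{U\}$.
- $B(U)$ consists of the elements of $D$ that cross $U$ and are dual to an edge at $g_U$.

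A chain in $C(U)$, together with its witnesses, is a ladder. An antichain in $C(U)$ consists of pairwise crossing hyperplanes, so it has at most $\Delta$ elements. Hence $|C(U)|\le\Delta\ell$. Clearly $|B(U)|\le\Delta$.

We check the conditions of Lemma 3.1. Condition (1) holds because no element of $A(U)$ crosses $U$.

For (2), let $U$ cross $V$, and let $W$ be minimal in $(P(U)\cup\{U\})\setminus P(V)$. By (6.1), $W\in A(U)$ and $W$ crosses $V$. By minimality, $P(W)\subset P(V)$. So $P(V)\cup\{W\}$ corresponds to a vertex, which is adjacent to $g_V$. Thus $W\in B(V)$.

For (3), suppose $W\in A(U)$ does not cross $V\in B(U)$. Then $W\in C(U)$, and $W\in P(V)$ by (6.1). The set $P(U)\cup\{V\}$ corresponds to a vertex, so $P(V)\subset P(U)$. A witness for $W\in C(U)$ is therefore also a witness for $W\in C(V)$. Lemma 3.1 now gives the first assertion.

Finally, suppose $Q$ has bounded degree and a factor system. Such a system is a family of convex subcomplexes, with boundedly many through each vertex. It contains all nontrivial combinatorial hyperplanes. It also contains the gate projection of one member to another whenever that projection has diameter at least a fixed $\xi$.

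Given a ladder of length $n$, let $F_1$ be a combinatorial hyperplane of $V_1$. For $j>1$, let $F_j$ be the gate projection to $F_{j-1}$ of a combinatorial hyperplane of $V_j$. The hyperplanes crossing $F_j$ are exactly those that cross all of $V_1,\dots,V_j$. So $W_j$ crosses $F_j$ but not $F_{j+1}$, and
$$F_1\supsetneq F_2\supsetneq\dots\supsetneq F_n\ne\emptyset .$$
The terms of diameter at least $\xi$ belong to the factor system and share a vertex, so there are boundedly many of them. The remaining terms have boundedly many vertices, so there are boundedly many of those too. Thus $n$ is bounded. ∎
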